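# Extremal Fatness and $f$-Vectors of 3-Spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $S$ be a polyhedral 2-sphere whose vertices and facets number $N$ altogether. Then $S$ has exactly $N-2$ edges, and some convex polytope has the same face numbers. Dimension 3 is very different. The *fatness* of a polyhedral 3-sphere is $(f_1+f_2)/(f_0+f_3)$, and Eppstein, Kuperberg and Ziegler showed that it can be $\Omega(N^{1/12})$, where $N=f_0+f_3$. We determine the correct exponent: the largest fatness is $N^{1/2-o(1)}$. The spheres are built from translation classes of triples in $\mathbb Z_p$.

It follows that infinitely many $f$-vectors of 3-spheres belong to no 4-polytope. In fact this holds for almost all of them.

We close with some open questions.

## 1 Introduction

Steinitz [12] determined the face numbers of 3-dimensional polytopes, and his answer is equally valid for polyhedral 2-spheres. One dimension higher, a basic problem is to tell which restrictions on face numbers come from topology and which come from convexity (see [1, 4, 14]). This paper treats the central extremal question on the topological side: how many edges can a 3-sphere have if it has few vertices and few facets? Some terminology is needed first.

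**Cells, Spheres, and the Intersection Property:**

A *complex* is a finite regular CW complex, and its cells are taken to be closed. Cells of dimension 0, 1 and 3 are *vertices*, *edges* and *facets*. A complex has the *intersection property* if any two cells are disjoint or meet in a single cell. A *polyhedral 3-sphere*, or just a *3-sphere*, is a complex with this property that is homeomorphic to $S^3$. Such spheres are also called strongly regular. The boundary of every convex 4-polytope is one.

**Size and Fatness:**

The *$f$-vector* $(f_0,f_1,f_2,f_3)$ lists the number of cells of each dimension. For a 3-sphere, $f_0-f_1+f_2-f_3=0$. We call $f_0+f_3$ the *size* of the sphere and $(f_1+f_2)/(f_0+f_3)$ its *fatness*. Let $\Phi(N)$ be the largest fatness of a 3-sphere of size at most $N$.

**Results:**

Simplicial 3-spheres have fatness below 3, and it takes some effort to do much better. Eppstein, Kuperberg and Ziegler [4], who introduced the parameter, proved that $\Phi(N)=\Omega(N^{1/12})$. This is the best earlier bound known to us. Hinman [7] obtained fatness of inverse Ackermann order for spheres that are shellable and dual shellable, and Ziegler [15] found 4-polytopes with fatness approaching 9.

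We show that
$$\frac{c\,\sqrt N}{(\log N)^{3/2}}\;\le\;\Phi(N)\;\le\;3\sqrt N+13 .$$
This settles the exponent, though a logarithmic gap remains. The upper bound is a routine count in the style of [8], and the construction is the new part.

An incidence theorem of Edelsbrunner and Sharir [3] limits the fatness of 4-polytopes to $O(N^{1/3})$. So the face numbers alone show that our spheres are not polytopal. The first $f$-vectors of 3-spheres that belong to no 4-polytope, such as $(10,32,33,11)$, were found by Brinkmann and Ziegler [1]. Their method is a computer enumeration, and it leaves open whether there are infinitely many. We prove that 3-spheres of size at most $N$ have $N^{7/2-o(1)}$ different $f$-vectors, of which only $O(N^{10/3})$ are polytopal.

Our starting point is the complex of arithmetic triples of Linial, Newman, Peled and Rabinovich [9]. Its faces come in translation classes of $\mathbb Z_p$, and one class leads to the next by the recursion $d\mapsto 2d$ on differences. Its topology can therefore be read off from the classes, while an arithmetic identity excludes unwanted coincidences. We follow this scheme, but we use triples with arbitrary differences, and the recursion becomes $d\mapsto 1-c/d$. The classes now form a surface of size about $p^2$, and the complex is a circle bundle over it with about $p^3$ edges. The spheres of [4] also come from a manifold lying over a surface. Here the passage to a sphere has to be made at a cost nearly linear in the size of that surface.

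Section 2 collects the topological tools. The bundle is built in Section 3 and turned into a sphere in Section 4. Section 5 counts $f$-vectors, and Section 6 lists open problems.

## 2 Additional Notions and Facts from Piecewise Linear Topology

We work in the piecewise linear category [10]. All implied constants are absolute.

Our complexes have a large part that must be left intact and a small part on which we operate. A *pair* $(X,R)$ consists of a complex $X$ and a subcomplex $R$ such that:

- $X$ is a closed orientable 3-manifold, possibly disconnected;
- $R$ has the intersection property;
- every 2-cell of $R$ that lies in a facet outside $R$ is a triangle.

A *flag* of a facet is a chain consisting of a vertex, an edge and a 2-cell of that facet. A facet has four times as many flags as edges. The *weight* $w(X,R)$ is the total number of flags of the facets outside $R$. At most $4w(X,R)$ cells lie outside $R$.

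To *star* a pair, go over the cells outside $R$ by increasing dimension, and replace each by a cone over its already subdivided boundary.

**Observation 2.1.** *The starred complex $X'$ has the intersection property. Its cells outside $R$ are simplices, and $w(X',R)\le 24\,w(X,R)$. If a subcomplex $Z$ of $X$ misses $R$, then so does every cell of $X'$ that meets $Z$.*

*Proof.* A cell of $X'$ is given by a cell $\rho$ of $R$, possibly empty, and a chain of cells outside $R$ that contain $\rho$. It is the join of $\rho$ with the cone points of the chain. Two such cells meet in the cell given by $\rho\cap\rho'$ and the common part of the chains. If the chain is nonempty, then $\rho$ is a simplex, and so is the join. A facet outside $R$ is divided into at most as many tetrahedra as it has flags. Finally, if a member of the chain lies in $Z$, then $\rho\subseteq Z$, so $\rho$ is empty. ∎

Thus, after starring twice, the simplices that meet $Z$ form a regular neighbourhood $N(Z)$ that misses $R$. By moving the cone points of the second starring towards $Z$, we get a homeomorphism of $X$ that preserves every cell of $X$ and carries $N(Z)$ into any prescribed neighbourhood of $Z$.

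The next lemma joins points on the boundary of a ball at low cost. It is related to the $O(n\log n)$ bound of Sleator, Tarjan and Thurston [11] on flips between labelled triangulations. The proof appears in the appendix.

**Lemma 2.2.** *Let $S$ be a simplicial 2-sphere with $m$ triangles, in which $k\ge1$ disjoint pairs of vertices are given. Then $S$ is the boundary of a complex that is a 3-ball with $O(m+k\log k)$ flags, in which the pairs are joined by disjoint edge paths through the interior.*

An *integral surgery* on a link removes a solid torus around each component and glues in a new one, whose meridian crosses the old meridian once.

**Lemma 2.3.** *Let $(X,R)$ be a pair and let $L$ be a union of disjoint edge cycles that miss $R$. Some integral surgery on $L$ yields a pair $(\tilde X,R)$ of weight $O(w(X,R))$.*

*Proof.* Star twice, and let $V$ be a component of $N(L)$. The torus $\partial V$ has a meridian $\mu$ that is an edge cycle, namely the boundary of the disc dual to an edge of the once starred $L$. The complement of $\mu$ in $\partial V$ is connected. A shortest path of triangles in it, from one side of an edge of $\mu$ to the other, gives a simple closed curve $\lambda$. This curve crosses $\mu$ once and meets each triangle in at most one segment.

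Replace $V$ by the product complex $\partial V\times[0,1]$. Draw $\lambda$ and a parallel curve on the free end, attach a disc along each, and fill the two resulting spheres with balls. This is a solid torus with meridian $\lambda$, and its number of flags is linear in the size of $\partial V$. ∎

Lemma 2.3 gives no control over which integral surgery is performed. None is needed, by handle cancellation ([10, Chapter 6], [5, Proposition 4.2.9]).

**Fact 2.4.** *Let $W$ be an orientable 4-manifold obtained from a ball by attaching 1-handles, with belt spheres $\Sigma_1,\dots,\Sigma_k\subset\partial W$. Let $L_1,\dots,L_k$ be disjoint simple closed curves in $\partial W$, where $L_i$ crosses $\Sigma_i$ once transversally and misses the other belt spheres. Then every integral surgery on $\bigcup L_i$ turns $\partial W$ into $S^3$.*

Lastly, suppose that two polyhedral 3-spheres each have a tetrahedral facet. Removing these facets and identifying their boundaries gives a *connected sum*. It is again a polyhedral 3-sphere, because cells from different summands meet in the intersection of two faces of that tetrahedron. Its $f$-vector is the sum of the two $f$-vectors minus $(4,6,4,2)$.

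## 3 A Circle Bundle from Triples in $\mathbb Z_p$

Let $p$ be a large prime and put $\delta=\delta(p)=\tau(p-1)+\tau(p+1)$, where $\tau$ counts divisors. This section constructs the complex from which the fat part of our spheres is cut.

**Theorem 3.1.** *There is a compact orientable surface $B$, divided into triangles, and a complex $K\cong B\times S^1$, divided into tetrahedra, for which the projection $K\to B$ is simplicial and the following hold.*

1. *$B$ has $p^2/3-O(p\delta)$ triangles and $O(p\delta)$ vertices. All vertices lie on $\partial B$.*
2. *Over a vertex of $B$ lies a cycle of $p$ edges, its* rail. *Over an edge lies an annulus of $2p$ triangles, its* strip. *Each of these triangles has one rail edge, alternately on the two rails. Over a triangle lie $3p$ tetrahedra, each with exactly one rail edge.*
3. *Call the other edges of $K$* cross edges. *There are at most $p^3$ of them, and each lies in at most five tetrahedra. Each is opposite to the rail edge in at most one tetrahedron.*
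4. *A cross edge, or a 2-cell bounded by cross edges, is determined by its vertices.*
5. *The link of a rail edge is a path $w_0,\dots,w_s$ of distinct vertices. If $a,b<s$ and a cross edge joins $w_a$ to $w_b$, then $|a-b|=1$.*
6. *The links of two different rail edges share at most one vertex.*

Let $q(d)=d(1-d)$, and define arrows between the points of $\mathbb Z_p^2$ by
$$(t,c)\to(t',c')\iff c+c'=q(t'-t).$$

**Observation 3.2.** *Two distinct points have at most one common out-neighbour. Points with different first coordinates are joined in at most one direction.*

*Proof.* A common out-neighbour $(z,e)$ of $(t,c)$ and $(t',c')$ satisfies
$$c-c'=q(z-t)-q(z-t')=(t'-t)(1-2z+t+t').$$
This is impossible if $t=t'$. Otherwise it determines $z$, and hence $e$. The second assertion holds since $q(d)-q(-d)=2d$. ∎

We first define the surface. A triple $(d_0,d_1,d_2)\in\mathbb Z_p^3$ with sum 1 is *admissible* if its entries are distinct and differ from 0 and 1. At most $9p$ of the $p^2$ triples with sum 1 fail this.

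Take one oriented triangle $v_0v_1v_2$ for each admissible triple up to cyclic rotation. With indices mod 3, the side from $v_i$ to $v_{i+1}$ has *step* $d_i$, and the corner $v_i$ has *colour* $c_i=d_{i-1}d_i$. The three colours are distinct and nonzero, and
$$c_i+c_{i+1}=d_i(d_{i-1}+d_{i+1})=q(d_i).\tag{1}$$

A side with step $d$, leading from colour $c$ to colour $c'$, has *type* $(c,d,c')$. The type determines the side, since the triple must be $(c/d,\,d,\,c'/d)$. The *mate* of this side is the side of type $(c',1-d,c)$, if there is one. It would belong to the triple
$$\Big(\frac{c'}{1-d},\;1-d,\;\frac{c}{1-d}\Big),$$
whose sum is 1 by (1). Different sides give different triples here, so at most $9p$ sides lack a mate.

Glue every side to its mate, matching the colours. Mates have opposite directions, so the result is an oriented surface $B_0$. It has at most $9p$ boundary edges.

**Lemma 3.3.** *$B_0$ has $O(p\delta)$ interior vertices.*

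*Proof.* A corner is determined by its colour $c$ and its outgoing step $d$. Its incoming step is $c/d$. So the next corner around the same vertex, across the incoming side, has outgoing step
$$\mu_c(d)=1-c/d.$$
It therefore suffices to count the cycles of all the maps $\mu_c$, $c\ne0$, on the projective line over $\mathbb Z_p$.

The matrix of $\mu_c$ has characteristic polynomial $z^2-z+c$. For $c=1/4$ there are two cycles. Otherwise the ratio $\rho$ of the eigenvalues has some order $r$ dividing $p-1$ or $p+1$. Then $\mu_c$ has at most two fixed points, and all its other cycles have length $r$. Since $1/c=2+\rho+\rho^{-1}$, at most $r$ colours give the same $r$. The total number of cycles is at most $2p+(p+1)\delta$. ∎

Discard one triangle at each interior vertex of $B_0$. Let $B$ be the surface obtained by gluing the remaining triangles along all remaining pairs of mates. Corners are identified only as these gluings require. Then $B$ has no interior vertices and has $O(p\delta)$ boundary edges. This gives property 1.

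*Proof (of Theorem 3.1).* The vertices of $K$ are the pairs $(t,v)$, where $t\in\mathbb Z_p$ and $v$ is a vertex of $B$. The *label* of $(t,v)$ is $(t,c)$, where $c$ is the colour of $v$. We write $x\to y$ for vertices when this holds for their labels.

Fix a triangle $\Delta=v_0v_1v_2$ of $B$, and let $(t+d_i,v_{i+1})$ be the successor of $(t,v_i)$. Three steps add 1 to $t$. So the $3p$ vertices over $\Delta$ form one cyclic sequence $u_0,u_1,\dots$, with $u_j$ over $v_{j\bmod 3}$. The tetrahedra over $\Delta$ are
$$\{u_j,u_{j+1},u_{j+2},u_{j+3}\}.$$
Placing $u_j$ at height $j/3$ shows that they triangulate $\Delta\times(\mathbb R/p\mathbb Z)$. Indeed, each is the region between two consecutive triangles of the form $\{u_j,u_{j+1},u_{j+2}\}$. The rail edges are the $u_ju_{j+3}$.

Over a side from $v$ to $v'$ with step $d$ lies the strip with cross edges
$$(t,v)(t+d,v')\quad\text{and}\quad(t,v')(t+1-d,v),\qquad t\in\mathbb Z_p.\tag{2}$$
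The mate gives the same list, so we may glue the solid tori along these strips. This defines $K$. The gluing maps are rotations on each fibre. Hence $K$ is an oriented circle bundle over $B$, and it is trivial because every component of $B$ has boundary. Every simplex has distinct vertices, so $K$ is regular. Property 2 is now clear.

By (1) and (2), every cross edge carries an arrow $x\to y$. Its direction is unique by Observation 3.2. If the labels are $(t,c)$ and $(t+d,c')$, then the edge lies over the side of type $(c,d,c')$ or of type $(c',1-d,c)$. When both sides are present, they are glued. Thus
$$\text{a cross edge is determined by the labels of its ends.}\tag{3}$$

There are $p^3$ arrows, and so at most $p^3$ cross edges. Over a side of the first type our edge has the form $u_ju_{j+1}$. It lies in three tetrahedra there, and is opposite to the rail edge in one of them. Over a side of the second type it has the form $u_ju_{j+2}$. It lies in two tetrahedra there, and is opposite to the rail edge in neither. This proves property 3.

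A triangle of cross edges has the form $\{u_j,u_{j+1},u_{j+2}\}$. The arrows recover the order of its vertices, and the first two labels recover $\Delta$ and $j$. Together with (3), this gives property 4.

Consider next the rail edge from $x=(t,v)$ to $(t+1,v)$. Each corner at $v$ contributes one tetrahedron containing it. The other two vertices $w,w'$ of this tetrahedron satisfy $x\to w$, $x\to w'$ and $w\to w'$. If the corner has colour $c$ and outgoing step $d$, their first coordinates are $t+d$ and $t+\mu_c(d)$.

As $v$ lies on $\partial B$, these pairs line up as $w_0\to w_1\to\dots\to w_s$, following an orbit of $\mu_c$. Their labels are distinct. Otherwise the orbit would close up, and $v$ would be an interior vertex. Suppose that $w_a\to w_b$ with $a<s$. Then $w_b$ and $w_{a+1}$ are common out-neighbours of $x$ and $w_a$, whose labels differ. By Observation 3.2, $b=a+1$. This proves property 5.

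Finally, take rail edges starting at $x\neq x'$. If the labels of $x$ and $x'$ differ, the two links share at most one vertex by Observation 3.2. If the labels agree, a common vertex $w$ would give cross edges $xw$ and $x'w$ that violate (3). This proves property 6. ∎

**Remark 3.4.** Up to a change of coordinates, the arrow relation is the vanishing modulo $p$ of the Euler form for sheaves on the projective plane [2]. The sequences $(u_j)$ and the passage to a mate imitate the helices and mutations of Gorodentsev and Rudakov [6]. The proofs do not use this.

## 4 The Fattest 3-Spheres

We can now determine the growth of $\Phi$.

**Theorem 4.1.** *There is a constant $c>0$ such that, for all large $N$,*
$$c\,\sqrt N\,(\log N)^{-3/2}\le\Phi(N)\le 3\sqrt N+13 .$$

The lower bound comes from the following more precise statement.

**Theorem 4.2.** *For every large prime $p$ there is a polyhedral 3-sphere $S_p$ with a tetrahedral facet such that*
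$$f_0+f_3=O\big(p^2(\delta+\log p)\big),\qquad f_1=p^3+O\big(p^2(\delta+\log p)\big).$$

The plan is to close up $K$, merge most of its tetrahedra into large pyramids, and remove the topology by a surgery that avoids the pyramids. Put $m=p^2\delta$, so that $K$ has $O(m)$ vertices and $O(m)$ rail edges.

Attach a disc to $K$ along every rail. For each edge of $\partial B$, its strip and the two adjacent discs form a 2-sphere, which we fill with a ball. These balls have $O(m)$ flags altogether. The resulting manifold is
$$Y=(B\times S^1)\cup(\partial B\times D^2)=\partial(B\times D^2).$$

By repeatedly removing a triangle together with an exposed edge, collapse $B$ to a graph $G$ on all its vertices. Choose a spanning tree in each component of $G$. Let $e_1,\dots,e_k$ be the remaining edges of $G$, and note that $k\le p^2$.

Adding an outer collar to $B$ gives a regular neighbourhood $B^+$ of $G$. It consists of a disc around each tree and a band along each $e_i$. Let $a_i$ be an arc across the $i$-th band that meets $G$ only at the midpoint of $e_i$. We identify $Y$ with $\partial(B^+\times D^2)$, keeping $B\times S^1$ fixed. Each component of $B^+\times D^2$ is an orientable 4-manifold made of a ball and 1-handles. The belt spheres are $\Sigma_i=\partial(a_i\times D^2)$, and $\Sigma_i$ meets $K$ exactly in the points over $a_i$.

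Next we find a small graph that runs through all the handles and avoids the vertices of $K$. A cross edge $g$ lies in two triangles of its strip. Join the midpoint of $g$ by segments to the midpoints of their two rail edges, and call this path the *connector* of $g$. It projects homeomorphically onto an edge of $B$. Different connectors meet only at their ends.

The connectors over an edge of $B$ form a cycle through all the midpoints on both of its rails. Consequently, the connectors over each of our spanning trees form a connected graph through all rail midpoints of that component. Choose a spanning tree in each of these graphs, and let $T$ be their union. Choose also one connector $\gamma_i$ over each $e_i$, and put
$$\Gamma=T\cup\gamma_1\cup\dots\cup\gamma_k .$$
This graph consists of $O(m)$ connectors. By projecting to $B$ we see that
$$T\text{ misses every }\Sigma_j,\quad \gamma_i\text{ crosses }\Sigma_i\text{ once transversally},\quad \gamma_i\text{ misses }\Sigma_j\text{ for }j\ne i.\tag{4}$$

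We come to the pyramids. *Mark* every tetrahedron of $K$ that contains a cross edge whose connector is in $\Gamma$. At each rail edge, mark also the tetrahedron that contains the last edge $w_{s-1}w_s$ of its link. By property 3, only $O(m)$ tetrahedra are marked.

The unmarked tetrahedra around a rail edge $xx'$ fall into maximal consecutive *runs*. Every run is followed by a marked tetrahedron, so there are $O(m)$ runs. Subdivide every rail edge at its midpoint $o$.

Consider a run of at least two tetrahedra, corresponding to a subpath $w_a,\dots,w_b$ of the link. Its union consists of the cones from $x$ and from $x'$ over a disc with boundary $o,w_a,\dots,w_b$. Erase the interior edges of this disc and draw a new edge from $w_a$ to $w_b$, the *chord*. The disc now consists of the triangle $ow_aw_b$ and a polygon $Q=w_a\cdots w_b$. Accordingly, we replace the run by two tetrahedra and the two pyramids $x*Q$ and $x'*Q$. Its boundary is unchanged.

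Do this for all such runs, and let $R$ consist of the pyramids and their faces.

**Claim 4.3.** *$R$ has the intersection property.*

*Proof.* Each pyramid is combinatorially a convex polytope. So it is enough to show that the common vertices of two pyramids, if any, are the vertices of a common face. Two pyramids with the same base meet in that base.

Let $P,P'$ have different bases $Q,Q'$. These share at most one vertex. For different rail edges this is property 6, and different runs at one rail edge have disjoint bases.

Let $y,z$ be two common vertices of $P$ and $P'$. One of them must be the apex of one of the pyramids, say of $P$. So $y$ and $z$ are joined by a cross edge in $P$. They are also joined by a cross edge in $P'$. This is clear if one of them is the apex of $P'$. Otherwise it follows from property 5, as $Q'$ does not contain the last vertex of its link. By property 4, the two edges coincide.

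The common vertices therefore form a clique of cross edges in both pyramids. The cross edges of a pyramid form a cone over a path. So the clique is a vertex, an edge, or a triangular face of each pyramid. In the last case the two triangles coincide, again by property 4. ∎

**Claim 4.4.** *$R$ has $O(m)$ vertices and facets, and $p^3+O(m)$ edges. There is a pair $(X,R)$ of weight $O(m)$, with underlying manifold $Y$, in which $\Gamma$ is a subcomplex disjoint from $R$.*

*Proof.* The vertices of $R$ are vertices of $K$, and each run gives at most two pyramids. The edges of $R$ are cross edges and $O(m)$ chords, so they number at most $p^3+O(m)$. On the other hand, $K$ has $p^3-O(m)$ tetrahedra, and all but $O(m)$ of them lie in runs of length at least two. In each of these, the edge opposite to the rail edge belongs to $R$. These edges are distinct by property 3.

The pyramids lie in unmarked tetrahedra and contain no rail midpoint. Every point of $\Gamma$ other than a rail midpoint lies in no unmarked tetrahedron. Thus $\Gamma$ misses $R$, and the triangles through which it passes were not erased.

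Subdivide these triangles along $\Gamma$ to obtain $X$. The facets outside $R$ are $O(m)$ tetrahedra and the balls attached to $K$. This last subdivision multiplies their number of flags by at most a constant. Each polygon $Q$ has pyramids of $R$ on both sides, and all other 2-cells of $R$ are triangles. So $(X,R)$ is a pair. ∎

*Proof (of Theorem 4.2).* Star $(X,R)$ twice. The neighbourhood $N(T)$ misses $R$ and consists of one ball in each component of $Y$. Each $\gamma_i$ meets it in two end segments. The rest of $\gamma_i$ is an edge path between two vertices of $\partial N(T)$, and these $k$ paths are disjoint.

Apply Lemma 2.2 to these pairs of vertices, in each ball that has any, and substitute the new ball for the old. The manifold is still $Y$, and the weight is $O(m+p^2\log p)$. The paths now close up to disjoint edge cycles $L_1,\dots,L_k$ that miss $R$.

As noted in Section 2, there is a homeomorphism $h$ of $Y$ that preserves every cell of $X$ and carries $N(T)$ so close to $T$ that it misses all the $\Sigma_i$. Outside $h(N(T))$, the curve $h(L_i)$ coincides with $\gamma_i$. By (4), the curves $h(L_i)$ satisfy the hypothesis of Fact 2.4 in every component. Hence every integral surgery on $\bigcup L_i$ turns each component of $Y$ into $S^3$.

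Perform the surgery given by Lemma 2.3, and star once more. By Observation 2.1 we get a disjoint union of polyhedral 3-spheres. It contains $R$ and has $O(m+p^2\log p)$ further cells. There are $O(p\delta)$ components, and each has at least three tetrahedral facets. Let $S_p$ be their connected sum. The face numbers follow from Claim 4.4. ∎

It remains to choose $p$. Titchmarsh [13] proved that $\sum_{p\le x}\tau(p\pm1)=O(x)$, the sum being over primes. So for a suitable constant $A$ and all large $x$,
$$\text{there are }\Omega(x/\log x)\text{ primes }p\in(x,2x]\text{ with }\delta(p)\le A\log x.\tag{5}$$

*Proof (of Theorem 4.1).* Let $x=\varepsilon\sqrt{N/\log N}$ for a small constant $\varepsilon>0$, and take $p$ as in (5). Then $S_p$ has size at most $N/2$ and at least $x^3/2$ edges. Its fatness is at least $x^3/N$, which gives the lower bound.

For the upper bound, take any 3-sphere and let $I$ be its number of vertex–facet incidences. The graph of a facet is simple and planar, so it has at most three times as many edges as vertices. Every edge lies in at least three facets, and hence $f_1\le I$.

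Count the triples $(v,F,F')$ in which $v$ is a vertex of both facets $F$ and $F'$. By Cauchy–Schwarz there are at least $I^2/f_0$. Those with $F=F'$ number $I$. Those in which $F\cap F'$ is a vertex or an edge number at most $2f_3^2$. Those in which it is a 2-cell number at most $6I$, since the lengths of the 2-cells of $F$ add up to twice its number of edges. Therefore $I^2\le f_0(2f_3^2+7I)$, and
$$f_1\le I\le f_3\sqrt{2f_0}+7f_0.\tag{6}$$
Since $f_1+f_2=2f_1+f_3-f_0$, the bound follows. ∎

## 5 Non-Polytopal $f$-Vectors

Here we compare the two sets of $f$-vectors.

**Theorem 5.1.** *The 3-spheres of size at most $N$ have between $\Omega\big(N^{7/2}(\log N)^{-5/2}\big)$ and $O(N^{7/2})$ different $f$-vectors. Only $O(N^{10/3})$ of these are $f$-vectors of 4-polytopes.*

We use the incidence bound of Edelsbrunner and Sharir in the following form (see also [4]).

**Proposition 5.2** ([3])**.** *A convex 4-polytope has $O\big((f_0f_3)^{2/3}+f_0+f_3\big)$ vertex–facet incidences.*

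*Proof (of Theorem 5.1).* An $f$-vector is determined by $(f_0,f_1,f_3)$, and there are at most $N^2$ choices for $(f_0,f_3)$. For spheres $f_1=O(N^{3/2})$ by (6). For polytopes $f_1\le I=O(N^{4/3})$. This gives both upper bounds.

Let $x$ be as in the proof of Theorem 4.1, so that $N=\Theta(x^2\log x)$, and let $D$ be a large constant. Among the primes in (5) we can select $\Omega(x/\log^2x)$ that differ pairwise by at least $D\log x$. The corresponding spheres $S_p$ have size at most $N/2$. Their numbers of edges differ pairwise by at least
$$3Dx^2\log x-O(x^2\log x)>N.$$

Now consider the 4-simplex, the cyclic 4-polytope with six vertices, and the pyramid over a square pyramid. Each has at least four tetrahedral facets. A connected sum with their boundaries increases $(f_0,f_1,f_3)$ by
$$(1,4,3),\qquad(2,9,7),\qquad(2,7,4),$$
respectively. These vectors are linearly independent.

Add up to $N/100$ copies of each to $S_p$. This gives $\Omega(N^3)$ different $f$-vectors of size at most $N$. The number of edges grows by at most $N/5$, so different primes give disjoint families. In total there are $\Omega(N^3x/\log^2x)$ vectors, as claimed. ∎

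## 6 Open Problems

- Is $\Phi(N)=\Theta(\sqrt N)$? Logarithms enter our proof in two places, the short cycles of Lemma 3.3 and the sorting in Lemma 2.2.
- Applied to the dual sphere, (6) gives $f_1=O(f_0\sqrt{f_3}+f_3)$. Is this nearly tight throughout the range $f_0\le f_3\le f_0^2/4$? Our spheres deal with one end of this range, and neighbourly polytopes with the other.
- How fat can a sphere be if it must be shellable, or both shellable and dual shellable as in [7]? The surgery gives no control over these properties.
- Our results say nothing new about how fat convex 4-polytopes can be. Is the exponent $1/3$ that comes from Proposition 5.2 the right one?

## Appendix: Proof of Lemma 2.2

Call the $2k$ given vertices *terminals*. Give the pairs distinct binary names of length $r=\lceil\log_2k\rceil$. We construct simple closed curves $C_0,\dots,C_r$ on the sphere, each passing through all the terminals. Read from a suitable starting point, $C_j$ will list consecutively the terminals whose names have the same first $j$ digits.

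For $C_0$, take the boundary of a thin neighbourhood of a spanning tree of $S$, and push it so that it touches every vertex once. It cuts each triangle of $S$ into $O(1)$ discs. Its starting point is arbitrary.

Given $C_{j-1}$, view it as the equator. Choose a point $y$ on it just before the first terminal and a point $y'$ just after the last. The curve $C_j$ starts at $y$, visits in order the terminals whose $j$-th digit is 0, and reaches $y'$. Between these points it stays in the northern hemisphere. It then returns to $y$ through the southern hemisphere, visiting the other terminals in reverse order.

Each block of terminals splits into at most two consecutive blocks, as required. Moreover, $C_{j-1}\cup C_j$ divides the sphere into a complex with $O(k)$ cells. On $C_r$, the two terminals of every pair are consecutive.

We now divide $S^2\times[-1,r+1]$ into cells.

- At level $-1$ use $S$. At level 0 use $S$ subdivided by $C_0$.
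- At level $j$, for $1\le j\le r$, use $C_{j-1}\cup C_j$. At level $r+1$ use $C_r$.
- Between levels $-1$ and 0, use the products of the cells of $S$ with the interval.
- Between levels $j$ and $j+1$, for $0\le j\le r$, use the products of the interval with the terminals, with the arcs of $C_j$ between them, and with the two discs bounded by $C_j$.

Each level refines the divisions used immediately above and below it, so this is a regular complex. Cap level $r+1$ with one more facet. We obtain a ball with boundary $S$ and $O(m+k(r+1))$ flags. To join a pair, follow the vertical edges from both terminals up to level $r+1$, and use the arc of $C_r$ between them. These paths are disjoint. ∎
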